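\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cmod}{\operatorname{mod}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\En}{\mathcal E}
\newcommand{\Ns}{\mathcal N}
\newcommand{\Ws}{\mathcal W}
\newcommand{\An}{\mathcal A}
\newcommand{\cB}{\overline B}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Reciprocity and quasiconformality]{Reciprocity and quasiconformality in metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the analytic, one-sided geometric, two-sided geometric and quasi-M\"obius definitions of quasiconformality are equivalent on compact metric measure spaces that satisfy a conformally invariant condition on quadruples of points, which we call reciprocity. No doubling condition, volume bound or Poincar\'e inequality is assumed. The quasi-M\"obius condition refers to a canonical metric built from the modulus, and reciprocity forces this metric to be doubling. The metrics that arise are exactly those with the combinatorial Loewner property. Thus, although Kleiner's conjecture on Loewner metrics is false, every combinatorially Loewner space carries an analytic structure satisfying the Loewner estimates, unique up to quasiconformal equivalence. This applies to the Sierpi\'nski carpet and the Menger sponge.
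\end{abstract}

\maketitle

\section{Introduction}

The theory of quasiconformal mappings between metric measure spaces is at its most complete when the spaces are Ahlfors $Q$-regular and $Q$-Loewner. There all the usual definitions agree, and the inverse of a quasiconformal mapping is quasiconformal \cite{HK,HKST}. Williams \cite[Theorem 1.1]{W} showed that one part of this theory needs no hypotheses. For $Q>1$ and a homeomorphism $f\colon X\to Y$ of separable, locally finite metric measure spaces, the $K_O$-inequality
\begin{equation}\label{KO}
\Mod(\Gamma)\le K\Mod(f(\Gamma))\quad\text{for every curve family $\Gamma$}
\end{equation}
for the $Q$-modulus holds if and only if $f\in N^{1,Q}_{\rm loc}(X,Y)$ and $g_f^Q\le KJ_f$ almost everywhere. He also pointed out that the rest of the theory fails in this generality. In particular, \eqref{KO} does not imply the $K_I$-inequality
\begin{equation}\label{KI}
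\Mod(f(\Gamma))\le K'\Mod(\Gamma)\quad\text{for every curve family $\Gamma$.}
\end{equation}

There are two reasons to look for a wider setting than that of regular Loewner spaces. First, that class is not invariant under mappings satisfying \eqref{KO} and \eqref{KI}. For surfaces, Rajala \cite{Ra} found an invariant substitute, a reciprocity relation between the two moduli of a quadrilateral, but its formulation is two-dimensional. Second, the class misses basic examples. Kleiner \cite{Kl} conjectured that every approximately self-similar space with the combinatorial Loewner property is quasisymmetric to a regular Loewner space. Anttila and Eriksson-Bique \cite{AE} disproved this, and according to the preprints \cite{C1,C2} the standard Sierpi\'nski carpet is a counterexample.

In this paper we show that a single condition removes both difficulties.

\subsection*{Reciprocity and the inverse mapping.}
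Fix $Q>1$. By a \emph{space} we mean a compact, connected, locally connected metric space with more than one point, equipped with a finite Borel measure that is positive on nonempty open sets. We write $\Mod(E,F)$ for the $Q$-modulus of the curves joining $E$ to $F$. Following Ferrand \cite{Fe}, for distinct points $a,b,c,d$ put
\[
\lambda(ab|cd)=\inf\{\Mod(E,F): E\ni a,b\text{ and }F\ni c,d\text{ are disjoint continua}\},
\]
where $\inf\emptyset=\infty$. Four points can be paired in three ways, and we denote the resulting numbers by $\lambda_1\le\lambda_2\le\lambda_3$. A space is \emph{reciprocal} if there is $\kappa\ge1$ such that every four distinct points satisfy
\begin{gather}
\lambda_1>0\quad\text{and}\quad\lambda_2\ge1/\kappa,\tag{L}\label{L}\\
\lambda_1\le\kappa.\tag{U}\label{U}
\end{gather}
Thus at most one pairing has small modulus, and at least one has bounded modulus. Call $f$ \emph{quasiconformal} if it satisfies both \eqref{KO} and \eqref{KI}. Reciprocity is plainly a quasiconformal invariant.

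\begin{theorem}\label{inverse}
Let $f\colon X\to Y$ be a homeomorphism of spaces satisfying \eqref{KO}. If $X$ satisfies \eqref{L} and $Y$ satisfies \eqref{U}, then $f$ satisfies \eqref{KI}, with $K'$ depending only on $K$, $\kappa$ and $Q$.
\end{theorem}

When $X$ is reciprocal, the condition on $Y$ is therefore necessary and sufficient for \eqref{KI}. This includes the case where $X$ is a compact $Q$-regular $Q$-Loewner space, such as $\mathbb S^n$ with $Q=n$.

\subsection*{Uniformization and Kleiner's conjecture.}
The given metric of a reciprocal space need not have any controlled geometry. We shall see that another metric does. A \emph{gauge metric} for a space $X$ is a doubling, linearly locally connected metric $\theta$, inducing the topology of $X$, such that
\begin{equation}\label{gauge}
\phi(\Delta(E,F))\le\Mod(E,F)\le\Phi(\Delta(E,F))
\end{equation}
for all disjoint nondegenerate continua $E,F$. Here
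\[
\Delta(E,F)=\frac{\dist_\theta(E,F)}{\min(\diam_\theta E,\diam_\theta F)},
\]
the functions $\phi,\Phi\colon(0,\infty)\to(0,\infty)$ are nonincreasing, and $\Phi(t)\to0$ as $t\to\infty$. The modulus in \eqref{gauge} is computed with the given metric and measure of $X$, and only $\Delta$ refers to $\theta$. The \emph{combinatorial $Q$-Loewner property} of \cite{Kl,BK}, recalled in Section~\ref{sec:clp}, is the same inequality for the discrete moduli of $\theta$.

\begin{theorem}\label{uniform}
The following statements hold quantitatively.
\begin{enumerate}[(a)]
\item A space is reciprocal if and only if it has a gauge metric. Any two gauge metrics for it are quasi-M\"obius equivalent via the identity.
\item Every gauge metric has the combinatorial $Q$-Loewner property.
\item Every compact metric space $(Z,\theta)$ with the combinatorial $Q$-Loewner property carries a metric and a measure that make it a reciprocal space with gauge metric $\theta$.
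\end{enumerate}
\end{theorem}

The hardest assertion is the doubling property in (a). It shows in particular that a condition on four points at a time forces a space to be finite dimensional.

\subsection*{Equivalence of the definitions.}
With gauge metrics in hand, the full equivalence theorem extends to reciprocal spaces.

\begin{theorem}\label{equiv}
For a homeomorphism $f\colon X\to Y$ of reciprocal spaces, the following are quantitatively equivalent.
\begin{enumerate}[(I)]
\item $f\in N^{1,Q}(X,Y)$ and $g_f^Q\le KJ_f$ almost everywhere.
\item $f$ satisfies \eqref{KO}.
\item $f$ satisfies \eqref{KI}.
\item $f$ is quasi-M\"obius with respect to gauge metrics for $X$ and $Y$.
\end{enumerate}
\end{theorem}

A homeomorphism of compact metric spaces is quasi-M\"obius exactly when it is quasisymmetric, so we obtain the following.

\begin{corollary}\label{bijection}
Passing to a gauge metric gives a bijection from the quasiconformal equivalence classes of reciprocal spaces onto the quasisymmetry classes of compact spaces with the combinatorial $Q$-Loewner property.
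\end{corollary}

The standard Sierpi\'nski carpet, the standard Menger sponge and the boundaries of many hyperbolic Coxeter groups have the combinatorial Loewner property \cite{BK}. Each of them therefore carries an essentially unique reciprocal structure with the given gauge, and its quasisymmetric mappings are exactly those that satisfy the analytic definition (I) for this structure. On the other hand, a counterexample to Kleiner's conjecture yields a reciprocal space that is not quasiconformally equivalent to any $Q$-regular $Q$-Loewner space. So our results cannot be reduced to those of \cite{HK,HKST}.

\subsection*{Earlier work and methods.}
We construct the gauge metric by counting nested rings, an idea due to Bowditch \cite{Bow}. The proof that it is doubling uses Ramsey's theorem and the exclusion of an order property, in the manner of stability theory \cite{Sh}. To pass from rings to arbitrary curve families we use the criterion of \cite{W}. For Theorem~\ref{uniform}(c) we take limits of discrete extremal functions, as is done in the construction of $p$-energies on fractals \cite{Ki,MS}. We then apply the David--Semmes deformation \cite{DS} to a measure that need not be doubling, and bound the modulus from below by a compactness argument like that of Keith \cite{Ke}.

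\subsection*{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:rings} develops the consequences of reciprocity and ends with the finiteness result behind the doubling property, Theorem~\ref{finite}. We prove Theorem~\ref{uniform}(a) in Section~\ref{sec:gauge}, Theorems~\ref{inverse} and~\ref{equiv} in Section~\ref{sec:inverse}, and the rest of Theorem~\ref{uniform} in Section~\ref{sec:clp}.

\section{Preliminaries and Notation.}\label{sec:prelim}

The given metric and measure of a space $X$ are written $|x-y|$ and $\mu$. Balls, diameters and distances between sets always refer to the auxiliary metric $\theta$. The balls $B(x,r)$ and $\cB(x,r)$ are open and closed, respectively, and $\An(x,r,R)$ is the family of curves meeting both $\cB(x,r)$ and $X\setminus B(x,R)$. Constants $c,C>0$ depend only on $Q$ and the data of the statement being proved.

A continuum may be a point unless it is called nondegenerate. Connected open subsets of a space are arcwise connected. We often use the fact that if $u$ is continuous on a continuum $P$ and $[s,t]\subset u(P)$, then $u(P')=[s,t]$ for some subcontinuum $P'\subset P$.

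\subsection*{Modulus and energy}
The modulus $\Mod(\Gamma)$ is the infimum of $\int\rho^Q\,d\mu$ over the Borel functions $\rho\ge0$ with $\int_\gamma\rho\,ds\ge1$ for all rectifiable $\gamma\in\Gamma$. It is subadditive and, as $Q>1$, continuous along increasing unions. We refer to \cite{book} for this and for the calculus of upper gradients.

Let $\Ns$ be the class of continuous real functions with an upper gradient in $L^Q$. For $u\in\Ns$ let $g_u$ be the minimal weak upper gradient, and put
\[
\sigma_u=g_u^Q\mu,\qquad \En(u)=\sigma_u(X).
\]
We have $g_{u+v}\le g_u+g_v$, and $g_u=g_v$ almost everywhere on $\{u=v\}$. In particular, $\En(\max(u,v))+\En(\min(u,v))=\En(u)+\En(v)$. For $s<t$ we write
\[
[u]_s^t=\min\Bigl(1,\max\Bigl(0,\frac{u-s}{t-s}\Bigr)\Bigr).
\]
For disjoint nonempty closed sets $E,F$,
\begin{equation}\label{cap}
\Mod(E,F)=\inf\{\En(u):u\in\Ns,\ 0\le u\le1,\ u|_E=0,\ u|_F=1\}.
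\end{equation}
That continuous functions suffice here, in every complete separable space and for sets at positive distance, is a theorem of Eriksson-Bique and Poggi-Corradini \cite{EP}.

We use Williams's theorem in the following form, which is the implication from (IV) to (II) in the proof of \cite[Theorem 1.1]{W}, applied to $f^{-1}$.

\begin{proposition}[\cite{W}]\label{williams}
Let $f\colon X\to Y$ be a homeomorphism of spaces, and let $\mathcal C_\epsilon(U)$ denote the family of curves in $U$ whose endpoints $x,y$ satisfy $|x-y|\ge\epsilon$. If $\Mod(f(\mathcal C_\epsilon(U)))\le K'\epsilon^{-Q}\mu(U)$ for all open $U\subset X$ and all $\epsilon>0$, then \eqref{KI} holds.
\end{proposition}

\subsection*{Monotone functions}
A continuous function $u$ is \emph{monotone} if all the sets $\{u\le t\}$ and $\{u\ge t\}$ are connected or empty. The next lemma is a version of Lebesgue's straightening procedure.

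\begin{lemma}\label{straight}
Let $u\colon X\to[0,1]$ be continuous, equal to $0$ on a continuum $E$ and to $1$ on a continuum $F$. There is a monotone $v\colon X\to[0,1]$, with the same values on $E\cup F$, such that
\begin{enumerate}[(i)]
\item $\osc_Pv\le\osc_Pu$ for every continuum $P$;
\item for each $0<t<1$ there is a point at which $u=v=t$.
\end{enumerate}
If $u\in\Ns$, then $v\in\Ns$ and $\En(v)\le\En(u)$.
\end{lemma}

\begin{proof}
Let $u_1(x)$ be the minimum of $\max_Pu$ over the continua $P$ that contain $x$ and meet $E$. The minimum exists by compactness in the Hausdorff metric, so the sets $\{u_1\le t\}$ are connected. We have $u_1\ge u$, and
\[
u_1(y)\le\max\bigl(u_1(x),\max\nolimits_Pu\bigr)
\]
whenever $P$ is a continuum containing $x$ and $y$. Hence $\osc_Pu_1\le\osc_Pu$. Since points have arbitrarily small neighborhoods that are continua, $u_1$ is continuous, and it is locally constant on $\{u_1\ne u\}$.

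Now let $v(x)$ be the maximum of $\min_Pu_1$ over the continua that contain $x$ and meet $F$. By the same reasoning $v$ is continuous, satisfies (i), has connected sets $\{v\ge t\}$, and is locally constant on $\{v\ne u_1\}\cup\{u_1\ne u\}$. For $0\le t<1$, the set $\{v>t\}$ is the component of $\{u_1>t\}$ containing $F$. Its complement is the union of the connected set $\{u_1\le t\}$ and the remaining components, whose closures meet that set. So $v$ is monotone. Any boundary point of $\{v\le t\}$ satisfies (ii). Finally, (i) shows that upper gradients of $u$ are upper gradients of $v$.
\end{proof}

Thus, when $E$ and $F$ are continua, we may restrict \eqref{cap} to monotone functions.

\subsection*{Gauge metrics}
A metric is \emph{linearly locally connected} (LLC) if there is $L_0$ such that any two points of $\cB(x,r)$ lie in a continuum in $\cB(x,L_0r)$, and any two points outside $B(x,r)$ lie in a continuum outside $B(x,r/L_0)$. After increasing $L_0$, we may take these continua to be arcs. Taking components of $\cB(x,L_0r)$ and of $X\setminus B(x,Lr/2L_0)$, we see the following.
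\begin{equation}\label{hull}
\parbox{0.85\textwidth}{For each $T$ there is $L$ such that, if $B(x,Lr)\ne X$, then $\cB(x,r)$ and $X\setminus B(x,Lr)$ lie in continua $E,F$ of diameter at least $r$ with $\Delta(E,F)\ge T$.}
\end{equation}

For a doubling LLC metric, the upper bound in \eqref{gauge} is equivalent to the existence of $L\ge2$ such that
\begin{equation}\label{ann}
\Mod(\An(x,r,Lr))\le L\quad\text{for all $x$ and $r$.}
\end{equation}
Indeed, \eqref{hull} gives one direction. Conversely, \eqref{ann} bounds $\Mod(E,F)$ in terms of $\Delta(E,F)$, by covering the smaller continuum with boundedly many small balls. Averaging admissible functions supported in $n$ disjoint annuli gives
\begin{equation}\label{decay}
\Mod(\An(x,r,L^nr))\le Ln^{1-Q},
\end{equation}
so the bound tends to $0$ as $\Delta\to\infty$.

A homeomorphism is \emph{quasi-M\"obius} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that a quadruple with cross-ratio
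\[
t=\frac{\theta(a,b)\theta(c,d)}{\theta(a,c)\theta(b,d)}
\]
is mapped to one with cross-ratio at most $\eta(t)$. This cross-ratio is small if and only if $\Delta(\{a,b\},\{c,d\})$ is large, quantitatively \cite[Section 2]{BoK}, and it is inverted by exchanging $b$ and $c$. Hence $f$ is quasi-M\"obius if and only if, under both $f$ and $f^{-1}$, the value of $\Delta$ for the images of two-point sets tends uniformly to infinity with the value for the sets themselves. The same then holds for compact sets, since any two disjoint compact sets of positive diameter contain two-point subsets for which $\Delta$ is at most twice as large.

\section{Analysis of rings}\label{sec:rings}

Throughout this section $X$ is reciprocal with constant $\kappa$. We use \eqref{L} in the following form.
\begin{equation}\label{nocross}
\parbox{0.85\textwidth}{If $E,F$ and $E',F'$ are two pairs of disjoint continua, and each of $E,F$ meets each of $E',F'$, then one of the pairs has modulus at least $1/\kappa$.}
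\end{equation}

Put $\delta=3^{-Q}/2\kappa$. A \emph{ring} is a monotone function $u\in\Ns$ with $u(X)=[0,1]$ and $\En(u)\le\delta$. Its inside and outside are the continua $I(u)=\{u=0\}$ and $O(u)=\{u=1\}$. We write $u\prec v$ if $O(u)\cup I(v)=X$. This relation is transitive, and is equivalent to $1-v\prec1-u$. A \emph{chain} is a sequence of rings $u_1\prec\dots\prec u_n$.

The sets $\{0<u_k<1\}$ of a chain are disjoint, so averaging gives
\begin{equation}\label{series}
\Mod(I(u_1),O(u_n))\le\delta n^{1-Q}.
\end{equation}
Conversely, if $u$ is monotone, $u(X)=[0,1]$ and $\En(u)\le\delta n^{-Q}$, then the functions $[u]_{(k-1)/n}^{k/n}$ form a chain of length $n$.

Our first observation is that \eqref{nocross} localizes.

\begin{lemma}\label{cross}
Let $u$ be a ring, and let $E,F$ be continua, each meeting both $I(u)$ and $O(u)$. If $w\in\Ns$, $w\le s$ on $E$, and $w\ge t>s$ on $F$, then
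\[
(t-s)^Q\le2\kappa\,\sigma_w(\{0<u<1\}).
\]
\end{lemma}

\begin{proof}
Choose a continuum $F'\subset F$ with $u(F')=[1/3,2/3]$. The continua $\{u\le1/3\}$ and $\{u\ge2/3\}$ have modulus at most $3^Q\delta=1/2\kappa$, so $\Mod(E,F')\ge1/\kappa$ by \eqref{nocross}. The function $\min([w]_s^t,3u,3-3u)$ is $0$ on $E$ and $1$ on $F'$, and vanishes off $\{0<u<1\}$. Its energy is at most $(t-s)^{-Q}\sigma_w(\{0<u<1\})+1/2\kappa$.
\end{proof}

Summing over the rings of a chain yields the next statement.

\begin{corollary}\label{osc}
Let $u_1\prec\dots\prec u_n$ be a chain.
\begin{enumerate}[(i)]
\item If $E,F$ are disjoint continua, each meeting both $I(u_1)$ and $O(u_n)$, then $\Mod(E,F)\ge n/2\kappa$.
\item If $w\in\Ns$ is monotone and attains its maximum and minimum on $O(u_n)$, then $n(\osc_{I(u_1)}w)^Q\le2\kappa\,\sigma_w(\{u_n<1\})$.
\end{enumerate}
\end{corollary}

The rest of the section is devoted to the following result.

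\begin{theorem}\label{finite}
Let $\epsilon>0$, and let $S\subset X$ be a set all of whose quadruples satisfy $\lambda_1\ge\epsilon$. Then the cardinality of $S$ is bounded in terms of $\epsilon$, $\kappa$ and $Q$.
\end{theorem}

Fix such a set $S$. Let $\Ws$ be the family of monotone functions $w\colon X\to[0,1]$ with $\En(w)\le2\kappa$ that take each of the values $0$ and $1$ at two or more points of $S$. If $S$ is large, \eqref{U} produces many essentially different members of $\Ws$. Lemma~\ref{bridge} will show that they must disagree on sets of definite energy, and Lemma~\ref{stable} that at each point almost all of them agree.

\begin{lemma}\label{side}
There is $\epsilon_1>0$ with the following property. If $u$ is monotone, $u(X)=[0,1]$ and $\En(u)\le\epsilon_1$, then, possibly after replacing $u$ by $1-u$, every $w\in\Ws$ satisfies
\[
\osc_{\{u\le1/5\}}w\le10^{-3}\quad\text{and}\quad(\osc_{\{u=0\}}w)^Q\le2\kappa\,\sigma_w(\{u<1/5\}).
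\]
\end{lemma}

\begin{proof}
If $5^Q\epsilon_1<\epsilon$, then one of the continua $\{u\le2/5\}$ and $\{u\ge3/5\}$, say the first, contains at most one point of $S$. Every $w\in\Ws$ then takes the values $0$ and $1$ on $\{u\ge2/5\}$. When $\epsilon_1$ is small, $[u]_{1/5}^{2/5}$ splits into a long chain and $[u]_0^{1/5}$ is a ring. Apply Corollary~\ref{osc}(ii) to each of them.
\end{proof}

\begin{lemma}\label{bridge}
Let $v,w,w'\in\Ws$, and suppose that $w(a)=w'(a)$ at some point $a$. If there is a continuum $P$ with $\osc_Pv\ge1/6$ on which $|w-w'|\ge1/6$, then
\[
\sigma_v(\{|w-w'|>1/12\})\ge c.
\]
\end{lemma}

\begin{proof}
Put $\chi=[\,|w-w'|\,]_{1/12}^{1/6}$ and $\Omega=\{\chi>0\}$, so that $\En(\chi)\le C$. Fix an integer $m$ with $C/m\le\epsilon_1/2$. The interval $v(P)$ contains $m$ disjoint open intervals of length $1/6m$, and one of them, $J$, satisfies $\sigma_\chi(v^{-1}(J))\le\epsilon_1/2$. Let $\tau$ be the $18m$-Lipschitz function that is $1$ on the middle third of $J$ and $0$ off $J$, and let $\psi=\min(\chi,\tau\circ v)$. Then
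\[
\En(\psi)\le\epsilon_1/2+(18m)^Q\sigma_v(\Omega).
\]
If $\En(\psi)>\epsilon_1$ we are done, so assume otherwise.

We have $\psi(a)=0$, and $\psi=1$ on a continuum $P'\subset P$ with $\osc_{P'}v=1/18m$. Let $u$ be obtained from $1-\psi$ by Lemma~\ref{straight}, with $E=P'$ and $F=\{a\}$. Suppose that the conclusion of Lemma~\ref{side} holds for $1-u$. Since $\{u\ge4/5\}$ contains $a$, we have $|w-w'|\le2\cdot10^{-3}$, and so $\psi=0$, on this set. This contradicts Lemma~\ref{straight}(ii) with $t=4/5$.

The conclusion therefore holds for $u$. Since $\{u\le1/5\}$ contains $P'$, it is contained in $\Omega$, and $(18m)^{-Q}\le2\kappa\,\sigma_v(\Omega)$.
\end{proof}

Call $w_1,\dots,w_n\in\Ws$ a \emph{ladder} if there are $s\in\mathbb R$ and points $z_0,\dots,z_n$ such that, for each $q$, exactly $q$ of the values $w_i(z_q)$ are at least $s+1/36$ and the others are at most $s$.

\begin{lemma}\label{ladder}
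The length of a ladder is at most $C$.
\end{lemma}

\begin{proof}
We first note that if $\psi\in\Ns$, $\psi(X)=[0,1]$, and
\begin{equation}\label{dom}
|\psi(x)-\psi(y)|\le144\sup_{w\in\Ws}|w(x)-w(y)|\quad\text{for all $x,y$,}
\end{equation}
then $\En(\psi)>\epsilon_1$. Indeed, let $u$ be obtained by straightening $\psi$ between a minimum point and a maximum point. By Lemma~\ref{straight}(ii), the oscillation of $\psi$ is at least $1/5$ on both $\{u\le1/5\}$ and $\{u\ge4/5\}$. If $\En(\psi)\le\epsilon_1$, then Lemma~\ref{side} bounds one of these oscillations by $0.144$.

Given a ladder, let $H_1\ge\dots\ge H_n$ be the pointwise decreasing rearrangement of the functions $[w_i]_s^{s+1/36}$. It is obtained by repeatedly replacing two functions by their maximum and minimum, so $\sum\En(H_i)\le Cn$. Hence at least half of the indices satisfy $\En(H_i)\le2C$. Call these indices good. Note that $H_i(z_q)$ is $1$ for $i\le q$ and $0$ for $i>q$.

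To an interval $J=[i,j]$ with good endpoints $i<j$ we attach the function $\psi_J=[H_i-H_j]_{1/2}^1$. It satisfies \eqref{dom}, has energy at most $C$, vanishes at $z_0$, and equals $1$ at $z_q$ for $i\le q<j$. Intervals with disjoint interiors give disjoint sets $\{\psi_J>0\}$.

Let $k$ be a large integer and $m=k^3$, and suppose that there are more than $m^k$ good indices. By subdividing repeatedly into $m$ parts, we can choose $J_1\supset\dots\supset J_k$ so that the functions $\psi_l=\psi_{J_l}$ satisfy
\[
\sum_{l'<l}\sigma_{\psi_{l'}}(\{\psi_l>0\})\le Ck/m\qquad(1\le l\le k).
\]
Split $g_{\psi_l}$ into its part on $\bigcup_{l'>l}\{\psi_{l'}>0\}$ and the remainder. The first part has $L^Q$ norm at most $(C/k)^{1/Q}$, and the remainders are supported on disjoint sets. So $\psi=k^{-1}\sum\psi_l$ satisfies
\[
\En(\psi)^{1/Q}\le(C/k)^{1/Q}+(Ck^{1-Q})^{1/Q}.
\]
But $\psi$ satisfies \eqref{dom} and takes the values $0$ and $1$. This is a contradiction for large $k$.
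\end{proof}

\begin{lemma}\label{stable}
There is $n\le C$ such that, for every $M\ge2n$, each sufficiently long sequence in $\Ws$ has a subsequence $w_1,\dots,w_M$ with
\[
\#\{(i,k):|w_i(z)-w_k(z)|>1/12\}\le4nM\quad\text{for every $z\in X$.}
\]
The required length depends only on $n$ and $M$.
\end{lemma}

\begin{proof}
Let $n$ exceed the bound in Lemma~\ref{ladder}. Call $\lfloor36w(z)\rfloor$ the label of $w$ at $z$. Color each increasing $n$-tuple from the sequence by the set of all words of labels that it realizes at points of $X$. There are boundedly many colors, so by Ramsey's theorem there is a subsequence of length $M$ all of whose $n$-tuples have the same color.

Suppose that at some point $z$, for some integer $l$, this subsequence has $n$ labels that are at most $l-1$ and $n$ labels that are at least $l+1$. For each $0\le q\le n$, some $n$-tuple has exactly $q$ labels of the second kind and $n-q$ of the first at $z$. All these words are realized by $w_1,\dots,w_n$, which is therefore a ladder with $s=l/36$. This is impossible.

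Hence, at each point, after the $n-1$ largest and $n-1$ smallest values are discarded, the remaining labels differ by at most $1$. The remaining values then differ by less than $1/12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
We may assume that $S$ is finite and very large. Fix $o\in S$ and order the other points. Color each triple from $S\setminus\{o\}$ according to whether its first, second or third point is paired with $o$ in a pairing provided by \eqref{U}. By Ramsey's theorem there is a large monochromatic set $S'$. Let $a$ be the last point of $S'$ if the color is ``first'', and the first point otherwise. Then any two other points of $S'$ can be named $b,c$ in such a way that $\lambda(ab|co)\le\kappa$. So there is $w\in\Ws$ with $w(a)=w(b)=1$ and $w(c)=w(o)=0$.

By the pigeonhole principle, as long as $\#S'-1>3^{i-1}$, we can successively choose such data $b_i,c_i,w_i$ with
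\[
|w_j(b_i)-w_j(c_i)|\le1/3\quad\text{for all $j<i$.}
\]
For $j<i$ we then have $w_j(b_i)\le2/3$ or $w_j(c_i)\ge1/3$. By Ramsey's theorem, the same alternative holds throughout a long subsequence. We may assume that it is the first, since otherwise we can use $1-w_i,c_i,o$ in place of $w_i,b_i,a$. Pass to a further subsequence $w_1,\dots,w_M$ as in Lemma~\ref{stable}.

Let $j,k<i$ be distinct. The continuum $\{w_i=1\}$ contains $a$ and $b_i$, so it has a subcontinuum $P$ on which $\max(w_j,w_k)$ has range $[2/3,5/6]$. One of the two functions, say $w_j$, has oscillation at least $1/6$ on $P$, while $w_i-w_k\ge1/6$ there. Since $w_i(a)=w_k(a)$, Lemma~\ref{bridge} applies. Summing over triples gives
\[
c\binom M3\le\sum_j\sum_{i,k}\sigma_{w_j}(\{|w_i-w_k|>1/12\})\le M\cdot2\kappa\cdot4nM.
\]
This bounds $M$, and hence the cardinality of $S$.
\end{proof}

\section{The gauge of a reciprocal space.}\label{sec:gauge}

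In this section we prove Theorem~\ref{uniform}(a).

\begin{proposition}\label{exist}
Every reciprocal space has a gauge metric, with data depending only on $\kappa$ and $Q$.
\end{proposition}

\begin{proof}
Fix three distinct base points. A chain $u_1\prec\dots\prec u_n$ is \emph{based} if $O(u_n)$ contains at least two of them, and it \emph{encloses} the subsets of $I(u_1)$. Let $D(x,y)$ be the supremum of the lengths of the based chains enclosing $\{x,y\}$, or $0$ if there are none. Put $V_k(x)=\{y:D(x,y)\ge k\}$. By \eqref{series} and the condition $\lambda_1>0$, we have $D(x,y)<\infty$ for $x\ne y$.

\emph{Step 1: comparison of chains.} Let $u_1\prec\dots\prec u_n$ and $v_1\prec\dots\prec v_m$, $m\ge2$, be based chains enclosing a common point. Then $I(u_i)$ meets $I(v_1)$, and $O(u_i)$ meets $O(v_1)$ in a base point. By \eqref{nocross}, one of the sets $I(u_i)\cap O(v_1)$ and $O(u_i)\cap I(v_1)$ is empty. If the first is empty, then $I(u_i)\subset I(v_2)$. Taking $i=1$ and using symmetry, we obtain
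\begin{equation}\label{hyp}
D(x,z)\ge\min(D(x,y),D(y,z))-1.
\end{equation}
We also obtain the following.
\begin{equation}\label{splice}
\parbox{0.85\textwidth}{If $I(v_1)$ meets $O(u_i)$, then $u_1\prec\dots\prec u_{i-1}\prec v_2\prec\dots\prec v_m$ is a based chain of length $i+m-2$ enclosing $I(u_1)$.}
\end{equation}

\emph{Step 2: if $k\ge5$ and $V_k(x)\ne\emptyset$, then $V_k(x)$ is enclosed by a based chain of length at least $k-3$.} This is clear if $V_k(x)=\{x\}$. Otherwise choose $y'\in V_k(x)\setminus\{x\}$ for which $n=D(x,y')$ is least, and a based chain $u_1\prec\dots\prec u_n$ enclosing $\{x,y'\}$. If some $y\in V_k(x)$ belonged to $O(u_3)$, then \eqref{splice}, applied to a based chain of length at least $n$ enclosing $\{x,y\}$, would give $D(x,y')\ge n+1$. So $V_k(x)\subset I(u_4)$.

\emph{Step 3: the metric.} Suppose that $E,F$ are disjoint continua with
\begin{equation}\label{small}
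\Mod(E,F)<\delta(2n)^{-Q}.
\end{equation}
There is then a chain of length $2n$ with $E\subset I(u_1)$ and $F\subset O(u_{2n})$. One of $O(u_n)$ and $I(u_{n+1})$ contains two base points, so one of $E,F$ is enclosed by a based chain of length $n$.

It follows that a set in which $D(x,y)<n$ for all distinct $x,y$ satisfies the hypothesis of Theorem~\ref{finite} with $\epsilon=\delta(2n)^{-Q}$. Take a maximal such set for $n=k+3$, where $k\ge2$. By Step 2, $X$ is covered by finitely many closed sets, each of which is a point or is enclosed by a based chain of length $k$. The union of those that contain a given point $x$ is a neighborhood of $x$. As $x$ is not isolated, this neighborhood is contained in $V_k(x)$. In particular $D(x,x)=\infty$.

By \eqref{hyp} and Frink's metrization lemma \cite{Fr}, there is a metric $\theta$ with
\[
2^{-D-2}\le\theta\le2^{-D}.
\]
We have just shown that the identity $X\to(X,\theta)$ is continuous, so by compactness it is a homeomorphism.

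\emph{Step 4: the estimates.} Suppose that $B(x,128r)\ne X$, and let $k$ be the largest integer with $2^{-k}\ge4r$. Then $k\ge5$ and $\cB(x,r)\subset V_k(x)$. The first ring $u$ of the chain given by Step 2 satisfies
\[
\cB(x,r)\subset I(u),\qquad\{u<1\}\subset V_{k-4}(x)\subset B(x,128r).
\]
This proves \eqref{ann} and, since $O(u)$ is connected, the second half of the LLC condition. For the first half, observe that distinct points $x,y$ lie in a continuum of diameter at most $2^{-D(x,y)}\le4\theta(x,y)$. We may take the inside of the first ring of a longest based chain, or $X$ itself if $D(x,y)=0$.

Next let $E,F$ be nondegenerate continua satisfying \eqref{small}. As in Step 3, we may assume that there is a based chain with $E\subset I(u_1)$ and $F\subset O(u_n)$. Let $x\in E$, $y\in F$ and $m=D(x,y)$. Then $E$ is enclosed by a based chain of length at least $n+m-2$, by \eqref{splice} if $m\ge2$ and trivially otherwise. Hence $\diam E\le2^{4-n}\theta(x,y)$, and $\Delta(E,F)\ge2^{n-4}$. This gives the lower bound in \eqref{gauge}.

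Finally, any two disjoint continua that each contain two points of an $r/2$-separated subset of $B(x,r)$ have $\Delta\le4$. Such a subset therefore satisfies the hypothesis of Theorem~\ref{finite} with $\epsilon=\phi(4)$, and $\theta$ is doubling. The upper bound in \eqref{gauge} now follows from \eqref{ann}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}(a)]
Existence is Proposition~\ref{exist}. Conversely, let $\theta$ be any gauge metric for a space $X$. Then
\begin{equation}\label{lam}
\lambda(ab|cd)\ge\phi(\Delta(\{a,b\},\{c,d\})),
\end{equation}
and by the LLC condition $\lambda(ab|cd)\to0$ uniformly as $\Delta(\{a,b\},\{c,d\})\to\infty$. So $\Delta$ is large exactly when $\lambda$ is small, and any two gauge metrics are quasi-M\"obius equivalent. Moreover, the two pairings that separate a closest pair among four points have $\Delta\le1$. Thus \eqref{lam} implies \eqref{L}.

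To prove \eqref{U}, we first show that $\theta$ is annularly linearly connected. This means that, for some $T$, any two points $y,z$ of $\cB(x,2r)\setminus B(x,r)$ are joined by an arc in $\Omega=B(x,Tr)\setminus\cB(x,r/T)$. Choose continua $E\subset\cB(y,r/2)$ and $F\subset\cB(z,r/2)$ through $y$ and $z$, of diameter at least $r/2$. If they are disjoint, then $\Mod(E,F)\ge\phi(8)$, whereas by \eqref{decay} the curves from $E$ that leave $\Omega$ have smaller modulus when $T$ is large. In either case $y$ and $z$ lie in the same component of $\Omega$, as required.

We now apply a theorem of Mackay \cite{Ma}. In a complete, connected, doubling, annularly linearly connected space, any four points lie on a Jordan curve on which any two points $x,y$ bound a subarc of diameter at most $C\theta(x,y)$. The four points cut this curve into four arcs. Let $E$ be one of least diameter, and $F$ the opposite one. A subarc from $E$ to $F$ contains one of the other two arcs, so $\Delta(E,F)\ge1/C$. Hence $\lambda_1\le\Phi(1/C)$.
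\end{proof}

By \eqref{hull}, \eqref{gauge} and Lemma~\ref{straight}, every gauge metric has a constant $L_1\ge2$ with the following property.
\begin{equation}\label{round}
\parbox{0.85\textwidth}{If $B(x,L_1r)\ne X$, there is a ring $u$ with $\cB(x,r)\subset I(u)$ and $\{u<1\}\subset B(x,L_1r)$.}
\end{equation}

\begin{remark}
A compact $Q$-regular $Q$-Loewner space is LLC \cite[Theorem 3.13]{HK} and satisfies \eqref{ann}. Its own metric is thus a gauge metric, and it is reciprocal.
\end{remark}

\section{One-sided vs.\ two-sided quasiconformality.}\label{sec:inverse}

In this section we identify $Y$ with $X$ by means of $f$, and distinguish the two moduli by subscripts. We begin by showing that annuli in a gauge metric control all curve families.

\begin{proposition}\label{transfer}
Let $\theta$ be a gauge metric for $X$, and suppose that, for some $L\ge2$, we have $\Mod_Y(\An(x,r,Lr))\le L$ for all $x$ and $r$. Then \eqref{KI} holds, quantitatively.
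\end{proposition}

\begin{proof}
Put $T=L+3$. Two disjoint continua in $\cB(x,Tr)$ of diameter at least $r$ have $X$-modulus at least $\phi(2T)$. By \eqref{decay}, there is $\Lambda$ such that the curves joining them inside $B(x,\Lambda r)$ have at least half this modulus. Testing with a constant function, we see that one of these curves has length
\begin{equation}\label{short}
\text{at most }C\mu(B(x,\Lambda r))^{1/Q}
\end{equation}
in the given metric of $X$.

Let $r$ be small, let $\{x_i\}$ be a maximal $r$-separated set, and put
\[
m_i=\mu(B(x_i,(\Lambda+T)r)).
\]
Apply \eqref{short} to continua in $\cB(x_i,r)$ and $\cB(x_i,3r)\setminus B(x_i,2r)$, and pass to a subcurve. This gives a curve $\gamma_i$ in $\cB(x_i,2r)$ with diameter at least $r$ and length at most $C\mu(B(x_i,\Lambda r))^{1/Q}$. Pick $z_i\in\gamma_i$. If $\theta(x_i,x_j)\le(L+1)r$, then $\gamma_i$ and $\gamma_j$ either meet or are joined by a curve as in \eqref{short}, so
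\begin{equation}\label{centers}
|z_i-z_j|\le Cm_i^{1/Q}.
\end{equation}

Let $U\subset X$ be open and $P\subset U$ compact. Let $\nu$ denote the measure of $Y$. Choose $\rho_i$, admissible in $Y$ for $\An(x_i,r,Lr)$, with $\int\rho_i^Q\,d\nu\le2L$. Let $\rho$ be the maximum of $m_i^{1/Q}\rho_i$ over those $i$ for which $B(x_i,r)$ meets $P$. Since $\theta$ is doubling, $\int\rho^Q\,d\nu\le C\mu(U)$ for small $r$.

Let $\gamma\colon[0,1]\to P$ be rectifiable in $Y$. Starting with $t_0=0$, choose $i_k$ with $\gamma(t_k)\in B(x_{i_k},r)$, and let $t_{k+1}$ be the first later time, if there is one, at which $\gamma$ leaves $B(x_{i_k},Lr)$. The process stops by uniform continuity. Each completed piece contributes at least $m_{i_k}^{1/Q}$ to $\int_\gamma\rho\,ds_Y$, and \eqref{centers} applies to consecutive indices. The endpoints of $\gamma$ are within $\theta$-distance $Tr$ of the first and last points $z_{i_k}$. Therefore
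\[
|\gamma(1)-\gamma(0)|\le C\int_\gamma\rho\,ds_Y+o(1)\quad\text{as $r\to0$,}
\]
uniformly in $\gamma$. For small $r$, the function $2C\rho/\epsilon$ is thus admissible in $Y$ for $\mathcal C_\epsilon(P)$, and $\Mod_Y(\mathcal C_\epsilon(P))\le C\epsilon^{-Q}\mu(U)$. Exhaust $U$ by compact sets and apply Proposition~\ref{williams}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inverse}]
By \eqref{KO}, $X$ satisfies \eqref{U} with constant $K\kappa$, so it is reciprocal. Let $\theta$ be a gauge metric from Proposition~\ref{exist}. The rings \eqref{round} for the radii $t,L_1t,L_1^2t,\dots$ form a chain. By Corollary~\ref{osc}(i) and \eqref{KO}, there is therefore $L\ge2$ such that
\begin{equation}\label{big}
\Mod_Y(E,F)>2\cdot3^Q\kappa
\end{equation}
whenever $E,F$ are disjoint continua that each meet $\cB(x,t)$ and $X\setminus B(x,Lt)$.

Suppose that $B(a,L^3r)\ne X$, and choose $b,c,d$ at distances $Lr$, $L^2r$, $L^3r$ from $a$. By \eqref{big} with $t=Lr$, both $\lambda_Y(ac|bd)$ and $\lambda_Y(ad|bc)$ exceed $\kappa$. Hence $\lambda_Y(ab|cd)\le\kappa$. There is thus a monotone $w\colon Y\to[0,1]$, of $Y$-energy at most $2\kappa$, with $w(a)=w(b)=0$ and $w(c)=w(d)=1$.

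The continua $\{w=0\}$ and $\{w\ge1/3\}$ do not satisfy \eqref{big}. Taking $t=r$, we conclude that $w<1/3$ on $\cB(a,r)$. In the same way, using $\{w=1\}$, $\{w\le2/3\}$ and $t=L^2r$, we find that $w>2/3$ outside $B(a,L^3r)$. So
\[
\Mod_Y(\An(a,r,L^3r))\le2\cdot3^Q\kappa,
\]
and Proposition~\ref{transfer} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equiv}]
The equivalence of (I) and (II) is \cite[Theorem 1.1]{W}. That of (II) and (III) is Theorem~\ref{inverse}, applied to $f$ and to $f^{-1}$. If these conditions hold, a gauge metric for $X$ is also one for $Y$, and (IV) follows from Theorem~\ref{uniform}(a).

Assume (IV). If $L$ is large, then the sets $\cB(x,r)$ and $X\setminus B(x,Lr)$, defined by the gauge metric of $X$, have large relative distance $\Delta$ in the gauge metric of $Y$. By \eqref{ann} in $Y$, their $Y$-modulus is bounded. Proposition~\ref{transfer} gives (III).
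\end{proof}

\begin{remark}
Neither hypothesis of Theorem~\ref{inverse} can be omitted. Let $Q=n\ge2$ and let $f$ be the identity of $\mathbb S^n$. If the source is snowflaked and the target is standard, only \eqref{L} is missing. If the source is standard and the target carries an integrable, essentially unbounded weight that is at least $1$, only \eqref{U} is missing. In both cases \eqref{KO} holds and \eqref{KI} fails.
\end{remark}

\begin{remark}
Our terminology is consistent with that of \cite{Ra}. Let $Q=2$, and let $X$ be a metric $2$-sphere with finite Hausdorff $2$-measure. Rajala's reciprocity is equivalent to the existence of a quasiconformal mapping $\mathbb S^2\to X$, so it implies ours. Conversely, Ntalampekos and Romney \cite{NR1,NR2} construct a continuous monotone surjection $\mathbb S^2\to X$ satisfying \eqref{KO}, and show that it is a homeomorphism if the nonconstant curves through each point of $X$ have modulus zero. If $X$ is reciprocal in our sense, this holds by \eqref{decay}, and the mapping is quasiconformal by Theorem~\ref{inverse}. In higher dimensions we make no claim about parametrizations by $\mathbb S^n$.
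\end{remark}

\section{Combinatorially Loewner spaces}\label{sec:clp}

Let $(Z,\theta)$ be compact, connected, doubling and LLC, with more than one point. For $s>0$ let $N_s$ be a maximal $s$-separated set. Given a weight $\omega\colon N_s\to[0,\infty)$ and a curve $\gamma$, let $\omega(\gamma)$ be the sum of $\omega(y)$ over those $y$ for which $B(y,s)$ meets $\gamma$. Define
\[
\cmod_s(\Gamma)=\inf\Bigl\{\sum_{y\in N_s}\omega(y)^Q:\omega(\gamma)\ge1\text{ for all }\gamma\in\Gamma\Bigr\}.
\]
This is subadditive in $\Gamma$. The space has the \emph{combinatorial $Q$-Loewner property} if, with functions $\phi,\Phi$ as in \eqref{gauge},
\begin{equation}\label{clp}
\phi(\Delta(E,F))\le\cmod_s(E,F)\le\Phi(\Delta(E,F))
\end{equation}
for all $s>0$ and all disjoint continua $E,F$ of diameter at least $s$. We have built the LLC condition into the definition; it is shown in \cite[Section 2]{BK} to follow from the other conditions.

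Note that if $u$ is continuous, then the weight $\omega(y)=\osc_{B(y,s)}u$ satisfies $\omega(\gamma)\ge\osc_\gamma u$ for every curve $\gamma$.

\begin{proof}[Proof of Theorem~\ref{uniform}(b)]
Let $\theta$ be a gauge metric, let $L=L_1$ be as in \eqref{round}, and let $E,F$ be as in \eqref{clp}.

If $\dist(E,F)<3Ls$, then $E$ and $F$ are joined by an arc meeting boundedly many balls $B(y,s)$, and $\cmod_s(E,F)\ge c$. Otherwise let $\omega$ be an admissible weight, and let $\tilde\omega(y)$ be its sum over $N_s\cap B(y,4Ls)$. Choose $\rho_y$ admissible for $\An(y,s,Ls)$ with $\int\rho_y^Q\,d\mu\le2\delta$. Cut a curve from $E$ to $F$ at successive exit times, as in the proof of Proposition~\ref{transfer}. There is at least one completed piece, and every ball $B(y',s)$ meeting the curve has its center in one of the balls $B(y,4Ls)$ associated with a completed piece. So $\max_y\tilde\omega(y)\rho_y$ is admissible for the curves from $E$ to $F$, and $\Mod(E,F)\le C\sum\omega(y)^Q$. This proves the lower bound.

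For the upper bound, suppose first that both diameters are at least $2Ls$, so that neither continuum is contained in a ball $B(y,Ls)$. Let $u$ be a monotone competitor in \eqref{cap}. By \eqref{round} and Corollary~\ref{osc}(ii),
\[
\cmod_s(E,F)\le\sum_{y\in N_s}(\osc_{B(y,s)}u)^Q\le2\kappa\sum_{y\in N_s}\sigma_u(B(y,Ls))\le C\En(u).
\]
Thus $\cmod_s(E,F)\le C\Mod(E,F)$. If instead one of the diameters is less than $2Ls$, then $\cmod_s(E,F)\le C$ by doubling. When moreover $\Delta(E,F)$ is large, we can enlarge the continua within their $2Ls$-neighborhoods to reduce to the first case, changing $\Delta$ by a bounded factor.
\end{proof}

For the rest of the section, $(Z,\theta)$ has the combinatorial $Q$-Loewner property.

\begin{lemma}\label{limit}
There are $\Lambda\ge2$ and $C$ with the following property. Let $E,F$ be disjoint nondegenerate continua with $\Delta(E,F)\ge1$. Then there are a function $u\colon Z\to[0,1]$ with $u|_E=0$ and $u|_F=1$, a Borel measure $\sigma$ with $\sigma(Z)\le C$, and $t_0>0$, such that
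\[
|u(y)-u(z)|^Q\le\sigma(B^*(y,z))\quad\text{whenever }0<\theta(y,z)\le t_0.
\]
Here $B^*(y,z)=B(y,\Lambda\theta(y,z))\setminus\{y\}$.
\end{lemma}

\begin{proof}
For small $s$, choose a weight $\omega$ that is admissible for the curves from $E$ to $F$ and has $\sum\omega^Q\le2\Phi(1)$. Put $\ell=0$ on $E$. For $z\notin E$ put $\ell(z)=\min(1,\inf_\gamma\omega(\gamma))$, where $\gamma$ ranges over the curves from $E$ to $z$. Thus $\ell=1$ on $F$.

Let $\{\varphi_y\}$ be a continuous partition of unity subordinate to the balls $B(y,s)$, $y\in N_s$. Pick $z_y\in B(y,s)$, in $E\cup F$ if possible. The function $\sum\ell(z_y)\varphi_y$ is $0$ on $E$ and $1$ on $F$. Let $u_s$ be the monotone function obtained from it by Lemma~\ref{straight}, whose topological part involves no measure. By the LLC condition and Lemma~\ref{straight}(i), the number $\omega_s(y)=\osc_{B(y,s)}u_s$ is at most the sum of $\omega$ over $N_s\cap B(y,Cs)$. Hence the measure $\sigma_s$ that gives mass $\omega_s(y)^Q$ to each $y\in N_s$ has total mass at most $C$.

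Let $T$ be a large constant, let $t=\theta(y,z)>0$ satisfy $2T^2t<\min(\diam E,\diam F)$, and let $s\le t/2$. Suppose that $u_s$ takes the values $\alpha<\beta$ on $\{y,z\}$. The continua $\{u_s\le\alpha\}\supset E$ and $\{u_s\ge\beta\}\supset F$ have subcontinua on which $\theta(y,\cdot)$ has range $[Tt,2Tt]$. The curves joining these subcontinua have discrete modulus at least $\phi(4)$. By \eqref{hull} and \eqref{clp}, we can fix $T$ so that those which meet $\cB(y,t)$ or leave $B(y,T^2t)$ have discrete modulus at most $\phi(4)/2$. For the remaining curves, the restriction of $\omega_s/(\beta-\alpha)$ to the closed set
\[
A=\{x:t/2\le\theta(y,x)\le2T^2t\}
\]
is admissible. Therefore $|u_s(y)-u_s(z)|^Q\le2\sigma_s(A)/\phi(4)$.

Let $s\to0$ along an ultrafilter. Take $u$ to be the pointwise limit of $u_s$, and $\sigma$ the weak limit of $2\sigma_s/\phi(4)$. Since $A$ is closed, the conclusion holds with $\Lambda=3T^2$.
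\end{proof}

The next lemma lets us use countably many of these functions at once, with no loss in the constants.

\begin{lemma}\label{measure}
Let $\sigma_1,\sigma_2,\dots$ be Borel measures on $Z$ of mass at most $C_0$. There are a finite Borel measure $\mu$ of full support and continuous functions $h_j\ge1$ such that, for every $j$,
\[
\sigma_j\le h_j\mu\quad\text{and}\quad\int h_j\,d\mu\le C_0+4.
\]
\end{lemma}

\begin{proof}
Let $\mu_0$ be a probability measure of full support with $\sigma_j\ll\mu_0$ for all $j$, and put $h_0=1$. Given $\mu_{j-1}\ge\mu_0$, let
\[
k_j=\frac{d\sigma_j}{d\mu_{j-1}},\qquad\epsilon_j=\frac{2^{-j}}{\max_{i<j}\sup h_i}.
\]
Choose a continuous $h_j\ge1$ within $\epsilon_j$ of $k_j+1$ in $L^1(\mu_{j-1})$, and put $\mu_j=\max(1,k_j/h_j)\mu_{j-1}$. Then $\sigma_j\le h_j\mu_j$ and $\int h_j\,d(\mu_j-\mu_{j-1})\le\epsilon_j$. The measures $\mu_j$ therefore increase to a measure $\mu$ of mass at most $2$, and
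\[
\int h_j\,d\mu\le C_0+2+2\epsilon_j+\sum_{i>j}2^{-i}\le C_0+4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}(c)]
Let $L$ be given by \eqref{hull} for $T=1$. For each $x$ in a countable dense set and each rational $r>0$ with $B(x,Lr)\ne Z$, apply Lemma~\ref{limit} to the continua in \eqref{hull}. We obtain sequences $u_j,\sigma_j,t_j$. The functions $u_j$ separate points. Moreover, for all $x$ and $r$ with $B(x,4Lr)\ne Z$, one of them is $0$ on $\cB(x,r)$ and $1$ outside $B(x,4Lr)$. Let $\mu$ and $h_j$ be given by Lemma~\ref{measure}, and define
\begin{gather*}
q(y,z)=\min\bigl(\mu(B^*(y,z)),\mu(B^*(z,y))\bigr)^{1/Q},\\
|y-z|=\inf\Bigl\{\sum_kq(y_{k-1},y_k):y_0=y,\ y_1,\dots,\ y_m=z\Bigr\}.
\end{gather*}

\emph{The topology.} Since the center has been removed from $B^*(y,z)$, we have $|y-z|\le q(y,z)\to0$ as $z\to y$. If $\theta(y,z)\le t_j$, then
\begin{equation}\label{lip}
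|u_j(y)-u_j(z)|\le q(y,z)\sup\{h_j(x)^{1/Q}:x\in B^*(y,z)\cup B^*(z,y)\}.
\end{equation}
If $\theta(y,z)>t_j$, then both $B^*(y,z)$ and $B^*(z,y)$ contain a ball of radius $t_j$, so $q(y,z)$ is bounded below by a positive number depending on $j$. Each $u_j$ is therefore Lipschitz for $|y-z|$. It follows that $|y-z|$ is a metric, and by compactness it induces the topology of $Z$.

\emph{The upper bound.} As $z\to y$, nearly optimal sequences in the definition of $|y-z|$ stay in arbitrarily small neighborhoods of $y$. By \eqref{lip} and the continuity of $h_j$, the pointwise Lipschitz constant of $u_j$ is at most $h_j^{1/Q}$. So $h_j^{1/Q}$ is an upper gradient of $u_j$, and $\En(u_j)\le C$. This gives \eqref{ann}, and hence the upper bound in \eqref{gauge}.

\emph{The lower bound.} Let $E,F$ be disjoint nondegenerate continua, and let $\rho$ be admissible for the curves joining them. In estimating $\int\rho^Q\,d\mu$ from below we may assume, by the Vitali--Carath\'eodory theorem, that $\rho$ is lower semicontinuous and that $\rho\ge\epsilon$ for some $\epsilon>0$. Choose continuous functions $\rho_n\ge\epsilon$ increasing to $\rho$. For each $n$, if $s=s_n\le1/n$ is small enough, the weight
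\[
\omega(y)=\rho_n(y)\,\mu(B(y,2\Lambda s))^{1/Q}
\]
satisfies $\sum\omega^Q\le C\int\rho^Q\,d\mu$. This follows from the uniform continuity of $\rho_n$ and the bounded overlap of the balls.

Suppose that $2^QC\int\rho^Q\,d\mu<\phi(\Delta(E,F))$. By \eqref{clp}, some curve $\gamma$ from $E$ to $F$ has $\omega(\gamma)<1/2$. Among the centers of the balls that meet it we can find distinct points $y_0,\dots,y_m$, with $\theta(y_k,y_{k+1})<2s$, which start within $s$ of $E$ and end within $s$ of $F$. Since $|y_k-y_{k+1}|\le\mu(B(y_k,2\Lambda s))^{1/Q}$, we have
\[
\sum_{k<m}\rho_n(y_k)\,|y_k-y_{k+1}|<1/2.
\]

Let $\gamma_n\colon[0,l_n]\to Z$ be the step function that stays at each $y_k$ for time $|y_k-y_{k+1}|$ and ends at $y_m$. Then $l_n\le1/2\epsilon$, and $|\gamma_n(t)-\gamma_n(t')|\le|t-t'|+o(1)$ uniformly as $n\to\infty$. By the Arzel\`a--Ascoli argument, a subsequence converges uniformly to a $1$-Lipschitz curve $\gamma_\infty\colon[0,l]\to Z$ from $E$ to $F$. For each fixed $k$,
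\[
\int_{\gamma_\infty}\rho_k\,ds\le\int_0^l\rho_k(\gamma_\infty(t))\,dt=\lim_n\int_0^{l_n}\rho_k(\gamma_n(t))\,dt\le1/2.
\]
Letting $k\to\infty$ contradicts the admissibility of $\rho$. Hence $\Mod(E,F)\ge c\,\phi(\Delta(E,F))$.

So $\theta$ is a gauge metric for the space we have constructed, and this space is reciprocal by Theorem~\ref{uniform}(a).
\end{proof}

\end{document}
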